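\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\alb}{\mathsf{X}}
\newcommand{\xo}{\alb^\omega}
\newcommand{\G}{\Gamma}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\capa}{\mathsf{C}}
\newcommand{\cdim}{\mathop{\mathrm{c.dim}}}
\newcommand{\osc}{\mathop{\mathrm{osc}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{The Sierpi\'nski carpet does not attain its conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every metric space quasisymmetric to the standard Sierpi\'nski carpet has Hausdorff dimension strictly greater than the Ahlfors-regular conformal dimension of the carpet, by an amount bounded below in terms of the distortion. This answers a question of Bonk and Kleiner, and shows that the carpet is not quasisymmetric to a Loewner space. The same holds for all planar generalized Sierpi\'nski carpets. The proof compares a $p$-harmonic function at the critical exponent with its mirror images.
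\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Main results}

Boundaries of hyperbolic groups and limit spaces of contracting self-similar groups come with a class of metrics rather than with a single one. Conformal dimension, which goes back to P.~Pansu~\cite{pansu}, measures how small the Hausdorff dimension can be made within such a class. See~\cite{mackaytyson} for a survey.

\begin{defi}
Let $(X, d_0)$ be a compact metric space, and let $\eta$ be a homeomorphism of $[0,\infty)$. A metric $d$ on $X$ is \emph{$\eta$-quasisymmetric} to $d_0$ if
\[\frac{d(\xi,\zeta_1)}{d(\xi,\zeta_2)}\le\eta\left(\frac{d_0(\xi,\zeta_1)}{d_0(\xi,\zeta_2)}\right)\]
whenever $\xi\ne\zeta_2$. The metrics that are $\eta$-quasisymmetric to $d_0$ for some $\eta$ form the \emph{gauge} of $X$. A metric is \emph{Ahlfors $p$-regular} if there is a measure for which all balls of radius $r$, up to the diameter of $X$, have mass comparable to $r^p$. The \emph{(Ahlfors-regular) conformal dimension} $\cdim(X)$ is the infimum of the numbers $p$ such that the gauge contains an Ahlfors $p$-regular metric. It is \emph{attained} if the infimum is a minimum.
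\end{defi}

By a theorem of S.~Keith and B.~Kleiner and of M.~Carrasco Piaggio~\cite{carrasco}, the number $\cdim(X)$ is the critical exponent of a combinatorial modulus. V.~Nekrashevych~\cite{nek} proved a version of this theorem for limit spaces of contracting groups. For every $p$ above the conformal dimension he obtains a metric of dimension at most $p$ from a quasi-morphism on a free monoid. These constructions need the modulus to be small, so they do not reach the critical exponent itself.

Whether the critical exponent can be reached is the \emph{attainment problem}. It matters because optimal metrics have much stronger analytic properties than the others. For instance, M.~Bonk and B.~Kleiner~\cite{bonkkleiner} showed that an optimal metric of dimension greater than $1$ on the boundary of a hyperbolic group is Loewner. They deduced Cannon's conjecture for groups whose boundary attains its conformal dimension.

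The basic test case is the standard Sierpi\'nski carpet. Bonk and Kleiner asked whether its conformal dimension is attained~\cite[Problem~6.2]{bonkkleiner}. The Euclidean metric is not optimal~\cite{keithlaakso}, and the conformal dimension, numerically close to $1.8$~\cite{kwapisz}, is not known exactly. M.~Bourdon and B.~Kleiner~\cite{bourdonkleiner} proved that the carpet has the combinatorial Loewner property. A conjecture of Kleiner~\cite[Conjecture~7.5]{kleiner} therefore predicted a positive answer.

We show that the answer is negative, even if Ahlfors regularity is not required.

\begin{theorem}
\label{th:main}
Let $S$ be the standard Sierpi\'nski carpet or, more generally, a square carpet in the sense of Definition~\ref{def:carpet}. For every $\eta$ there exists $\epsilon>0$ such that every metric on $S$ that is $\eta$-quasisymmetric to the Euclidean metric has Hausdorff dimension at least $\cdim(S)+\epsilon$.
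\end{theorem}

One may also define conformal dimension by minimizing the Hausdorff or the Assouad dimension over the whole gauge. Both numbers are at most $\cdim(S)$; in fact they are equal to it, by a theorem of S.~Eriksson-Bique~\cite{eb}. An Ahlfors $p$-regular $p$-Loewner space has conformal dimension $p$, by a theorem of J.~Tyson~\cite{tyson}. Hence we get the following.

\begin{corollary}
A square carpet attains none of its Ahlfors-regular, Assouad, and Hausdorff conformal dimensions. It is not quasisymmetric to an Ahlfors $p$-regular $p$-Loewner space for any $p$.
\end{corollary}

The standard carpet, with its gauge, is the limit space of a contracting self-similar group~\cite[Section~6]{mnz}. So for this group none of the visual metrics associated in~\cite{nek} with quasi-morphisms is optimal.

The first counterexamples to Kleiner's conjecture were constructed by R.~Anttila and S.~Eriksson-Bique~\cite{ae1}. They are Laakso-type spaces in which the optimal flow avoids some tiles altogether. Attainment for such spaces is studied further in~\cite{aer}. The same two authors recently showed that Cartesian products of carpets do not attain their conformal dimension~\cite{ae2}. To our knowledge, the case of the carpet itself remained open. There is no topological obstruction, since J.~Cheeger and S.~Eriksson-Bique~\cite{ce} constructed Loewner spaces homeomorphic to the carpet.

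The obstruction that we find is the presence of mirror symmetries at all scales. Write $Q=\cdim(S)$, and suppose that an optimal metric exists. Blowing up a discrete $Q$-harmonic function at a typical point, we get a function $h$ whose oscillation on every tile is comparable to the diameter of the tile. Since $Q<2$, the function $h$ cannot be nearly constant on a continuum. This gives a Harnack inequality for the difference between $h$ and a multiple of its mirror image, although the equation is non-linear. We deduce that $h$ has no one-sided extremum at a point of a mirror. Finally, a look at two adjacent tiles on the side of a hole shows that every continuous function has either such an extremum or an ordinary local extremum.

Several ingredients have precedents. Blowing up at a point of differentiability is Cheeger's method~\cite{cheeger}. N.~Kajino and M.~Murugan~\cite{kajinomurugan} used blow-ups to reduce the attainment problem for the conformal walk dimension to harmonic functions. M.~Murugan and R.~Shimizu~\cite{muruganshimizu} showed that the measure of an optimal metric on the carpet would be comparable to an energy measure. Folding by reflections is used in~\cite{barlowbass,bourdonkleiner}. Deducing Harnack's inequality from Moser's logarithmic estimate~\cite{moser} and monotonicity is classical at the conformal exponent~\cite{granlund}; for the carpet see~\cite{muruganshimizu}. The new steps are Propositions~\ref{pr:harnack}, \ref{pr:level}, and~\ref{pr:mirror}.

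Apart from textbook facts, the proof uses only the description of $Q$ as a critical exponent (Theorem~\ref{th:critical}). The inequality $Q<2$ is essential for our argument, so the attainment problem for the Menger curve remains open.

\subsection{Structure of the paper}

Section~\ref{s:carpets} fixes the notation for carpets and reduces Theorem~\ref{th:main} to the unboundedness of certain sums of diameters (Theorem~\ref{th:sums}).

Section~\ref{s:energy} develops the potential theory on the graphs of tiles, including the Harnack inequality for differences.

In Section~\ref{s:bounded} we assume that the sums are bounded, construct the function $h$, and study its level sets.

Section~\ref{s:mirrors} uses reflections to obtain a contradiction.

\section{Square carpets}
\label{s:carpets}

We write $a\asymp b$ if the ratio $a/b$ is bounded above and below by positive constants. The letters $c$ and $C$ denote positive constants that may change from line to line. They may depend on the carpet and on the metric, but never on a tile or on a level.

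\subsection{Tiles and their graphs}

Fix an integer $N\ge 3$. The horizontal and vertical lines with coordinates in $N^{-n}\mathbb{Z}$ are the \emph{grid lines of level $n$}. They cut $[0,1]^2$ into closed \emph{squares of level $n$}.

\begin{defi}
\label{def:carpet}
Let $\alb$ be a set of squares of level $1$, not containing all of them, such that:
\begin{enumerate}
\item $\alb$ is invariant under the isometries of $[0,1]^2$;
\item $\alb$ contains every square meeting the boundary of $[0,1]^2$;
\item the union of the squares of $\alb$ is connected;
\item if two squares of $\alb$ have exactly one common point, then a third square of $\alb$ contains this point.
\end{enumerate}
The attractor $S$ of the homotheties mapping $[0,1]^2$ onto the squares of $\alb$ is called a \emph{square carpet}.
\end{defi}

These are the planar generalized Sierpi\'nski carpets of~\cite{barlowbass}.

\begin{example}
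If $N$ is odd, we can let $\alb$ consist of all squares except the central one. The case $N=3$ is the standard carpet.
\end{example}

We fix $S$ and write $Q=\cdim(S)$. The Euclidean metric is Ahlfors regular of dimension $\log|\alb|/\log N<2$. On the other hand, $S$ contains the product of an interval and a self-similar Cantor set of dimension $\log 2/\log N$, which gives $Q\ge 1+\log 2/\log N$, see~\cite{mackaytyson}. Thus
\[1<Q<2.\]

A \emph{tile of level $n$} is the image $K$ of $S$ under a composition $\psi_K$ of $n$ of the defining homotheties. A tile is connected and contains the boundary of its square. Hence two tiles of the same level intersect if and only if their squares do. For a tile $K$ of level $k$, let $K^{(1)}$ be the union of the tiles of level $k$ meeting $K$, and let $K^{(i+1)}$ be the union of the tiles of level $k$ meeting $K^{(i)}$.

Let $\G_n$ be the graph whose vertices are the tiles of level $n$, two tiles being adjacent if their squares share a side. It is connected. If $R$ is a union of tiles of levels at most $n$, then $\G_n(R)$ is the subgraph spanned by the vertices contained in $R$. A vertex of $\G_n(R)$ is an \emph{interior vertex of $R$} if all its neighbors in $\G_n$ are contained in $R$. Otherwise it is a \emph{boundary vertex of $R$}.

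A \emph{horizontal crossing} of $\G_n$ is a path from a vertex meeting the left side of $[0,1]^2$ to a vertex meeting the right side. \emph{Vertical crossings} are defined similarly. Since $\G_n$ is a subgraph of the square grid, every horizontal crossing has a common vertex with every vertical one.

Let $\tau\colon\R\to[0,1]$ be the distance to $2\mathbb{Z}$. The \emph{fold of level $k$} is the map $\pi_k(x,y)=(\tau(N^kx),\tau(N^ky))$.

\begin{lemma}
\label{lem:tiles}
Let $K$ be a tile of level $k<n$.
\begin{enumerate}
\item The tiles of level $n$ containing a given point span a connected subgraph of $\G_n$.
\item The fold $\pi_k$ maps $\G_n(K)$ isomorphically onto $\G_{n-k}$. Adjacent vertices lying in different tiles of level $k$ have the same image.
\item Let $\gamma$ be a path in $\G_n(K^{(1)})$ from a vertex contained in $K$ to a boundary vertex of $K^{(1)}$. Then the union of its tiles is a continuum of diameter at least $N^{-k}$, and $\pi_k(\gamma)$ contains a crossing of $\G_{n-k}$.
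\end{enumerate}
\end{lemma}

\begin{proof}
The first statement follows by induction on $n$ from conditions (2) and (4) of Definition~\ref{def:carpet}. The second follows from condition (1). In the third, the continuum meets both $K$ and a tile of level $k$ disjoint from $K$. Their squares are separated by a whole row or column of squares. So the continuum meets two consecutive parallel grid lines of level $k$, and these are folded onto opposite sides of $[0,1]^2$.
\end{proof}

We identify $\xo$ with the space of decreasing sequences of tiles $S=K_0\supset K_1\supset\cdots$, where $K_k$ has level $k$, and tiles with the corresponding cylinder sets. A finite measure on $\xo$ is then the same as a non-negative function on tiles that is additive under subdivision. We will use the following form of Lebesgue's theorem. If $\nu$ and $m$ are finite measures on $\xo$, then for $m$-almost every sequence $(K_k)$ we have
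\begin{equation}
\label{eq:lebesgue}
|\nu-am|(K_k)=o(m(K_k)),
\end{equation}
where $a$ is the value at this sequence of the density of the absolutely continuous part of $\nu$.

\subsection{Metrics and sums of diameters}

Denote by $|A|$ the Euclidean diameter of $A\subset S$, and by $|A|_d$ its diameter in a metric $d$. If $d$ is $\eta$-quasisymmetric to the Euclidean metric, $A\subset B$, and $|A|>0$, then
\begin{equation}
\label{eq:qs}
\frac{1}{2\eta(|B|/|A|)}\le\frac{|A|_d}{|B|_d}\le\eta\left(\frac{2|A|}{|B|}\right),
\end{equation}
see~\cite[Proposition~10.8]{heinonen}. In particular, $|A|\asymp|B|\asymp|A\cup B|$ implies $|A|_d\asymp|B|_d$. We will use this without comment. It applies, for example, to a tile and its parent, to neighboring tiles, and to $K$ and $K^{(i)}$ for bounded $i$.

Let $\M_\eta$ be the set of metrics of diameter $1$ on $S$ that are $\eta$-quasisymmetric to the Euclidean metric. By~\eqref{eq:qs} and the Arzel\`a--Ascoli theorem, $\M_\eta$ is compact with respect to uniform convergence on $S\times S$. If $d\in\M_\eta$ and $K$ is a tile, then the \emph{zoom}
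\[d_K(\xi,\zeta)=d(\psi_K(\xi),\psi_K(\zeta))/|K|_d\]
also belongs to $\M_\eta$. Denote
\[\Sigma_n(d)=\sum_{v\in\G_n}|v|_d^Q,\]
where the sum is over the vertices. Sections~\ref{s:energy}--\ref{s:mirrors} are devoted to the proof of the following statement.

\begin{theorem}
\label{th:sums}
For every metric $d$ in the gauge of $S$ we have $\sup_n\Sigma_n(d)=\infty$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:main}, assuming Theorem~\ref{th:sums}]
The open sets $\{d\colon\Sigma_n(d)>2\}$, $n\ge 1$, cover $\M_\eta$. So finitely many of them, say those with $n\le L$, cover it. By~\eqref{eq:qs} there is $\epsilon>0$ such that $|v|_d^\epsilon\ge 1/2$ for all $d\in\M_\eta$ and all tiles $v$ of level at most $L$. Put $s=Q+\epsilon$.

Let $d\in\M_\eta$. Applying the above to its zooms, we see that every tile $K$ can be subdivided into tiles $K'$, between $1$ and $L$ levels deeper, so that $\sum|K'|_d^s\ge|K|_d^s$. Start with mass $1$ on $S$ and repeat this subdivision, sharing the mass of $K$ among the tiles $K'$ in proportion to $|K'|_d^s$. We get a probability measure $m$ on $\xo$ with $m(K)\le|K|_d^s$ for all tiles used in the process. Every tile lies at most $L$ levels below one of these, so $m(K)\le C|K|_d^s$ for all $K$.

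A set $A\subset S$ with $|A|>0$ meets a bounded number of tiles of a level $k$ with $N^{-k}\asymp|A|$, and each of them has $d$-diameter at most $C|A|_d$. Hence the push-forward $\mu$ of $m$ to $S$ satisfies $\mu(A)\le C|A|_d^s$ for all Borel sets $A$. By the mass distribution principle, the Hausdorff dimension of $(S,d)$ is at least $s$.
\end{proof}

\section{Combinatorial energy}
\label{s:energy}

\subsection{Harmonic functions}

Orient the edges of $\G_n$ arbitrarily. For a function $u$ on the vertices and an edge $e=(v,v')$, write $\nabla u(e)=u(v')-u(v)$. The \emph{energy} of $u$ in $R$ is
\[\E(u,R)=\sum_{e\in\G_n(R)}|\nabla u(e)|^Q,\]
and $\E(u)=\E(u,S)$. We write $\osc(u,R)$ for the difference between the maximum and the minimum of $u$ on $R$.

Let $\Phi(t)=\mathrm{sign}(t)|t|^{Q-1}$. We say that $u$ is \emph{harmonic at $v$} if
\[\sum_{v'\sim v}\Phi(u(v')-u(v))=0,\]
and \emph{harmonic in $R$} if it is harmonic at all interior vertices of $R$. Harmonicity is preserved by adding constants and by multiplying by real numbers. If $u$ is harmonic at every vertex where $\varphi\ne 0$, then
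\begin{equation}
\label{eq:weak}
\sum_e\Phi(\nabla u(e))\nabla\varphi(e)=0.
\end{equation}

\begin{defi}
A function $z$ on $\G_n(R)$ is \emph{monotone in $R$} if every vertex $v$ is joined in $\G_n(R)$ to a boundary vertex of $R$ by a path on which $z\ge z(v)$, and also by a path on which $z\le z(v)$.
\end{defi}

\begin{lemma}
\label{lem:monotone}
If $R\ne S$ and $f$, $g$ are harmonic in $R$, then $z=f-g$ is monotone in $R$.
\end{lemma}

\begin{proof}
Let $A$ be the component of $v$ in the subgraph of $\G_n(R)$ spanned by $\{z\ge z(v)\}$. Suppose that all vertices of $A$ are interior. Applying~\eqref{eq:weak} to $f$ and $g$, with $\varphi$ the indicator of $A$, we get
\[\sum\bigl(\Phi(f(v_1)-f(v_2))-\Phi(g(v_1)-g(v_2))\bigr)=0,\]
where the sum is over adjacent pairs $v_1\in A$, $v_2\notin A$. The sum is non-empty, since $\G_n$ is connected. Every term is positive, since $z(v_1)>z(v_2)$. This is a contradiction. The second path is obtained by exchanging $f$ and $g$.
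\end{proof}

\subsection{Crossings}

For $\delta>0$ and $p\ge 1$, let $M_p(\delta,n)$ be the infimum of $\sum_v\rho(v)^p$ over all functions $\rho\ge 0$ on the tiles of level $n$ such that $\sum_{v\cap\gamma\ne\emptyset}\rho(v)\ge 1$ for every curve $\gamma\subset S$ of diameter at least $\delta$. The following result is known for all connected, locally connected, approximately self-similar compact spaces. The choice of the covers used to define the modulus changes it only by a bounded factor.

\begin{theorem}
\label{th:critical}
For all sufficiently small $\delta$ we have $\inf_nM_Q(\delta,n)>0$.
\end{theorem}

Indeed, $Q$ is the infimum of the exponents $p$ for which $M_p(\delta,n)\to 0$, by~\cite{carrasco}. The modulus is submultiplicative, and hence bounded away from zero at this critical exponent, by~\cite[Section~3]{bourdonkleiner}. The corresponding statements for Schreier graphs of contracting groups are in~\cite[Section~4]{nek}.

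For $n\ge 1$, let $\capa_n$ be the minimal energy of a function on $\G_n$ equal to $0$ on the vertices meeting the left side of $[0,1]^2$, and to $1$ on those meeting the right side. Let $u_n$ be a minimizer. It takes values in $[0,1]$ and is harmonic at all other vertices.

\begin{proposition}
\label{pr:crossing}
We have $\inf_n\capa_n>0$. Consequently, for every $n\ge 1$ and every function $w\ge 0$ on the edges of $\G_n$, there are a horizontal and a vertical crossing of $w$-length at most $C\|w\|_Q$.
\end{proposition}

\begin{proof}
Take $\delta$ as in Theorem~\ref{th:critical}, and $k$ with $3N^{-k}\le\delta$. Let $F_1=u_n\circ\pi_k$, and let $F_2$ be defined in the same way from the reflection of $u_n$ in the diagonal. These are functions on $\G_{n+k}$ of energy $|\alb|^k\capa_n$. Put
\[\rho(v)=\sum_{e\ni v}(|\nabla F_1(e)|+|\nabla F_2(e)|).\]
A curve of diameter at least $\delta$ meets two consecutive parallel grid lines of level $k$. By Lemma~\ref{lem:tiles}(1), the tiles meeting the curve span a connected subgraph, and on this subgraph $F_1$ or $F_2$ takes both values $0$ and $1$. So $\rho$ is admissible, and $M_Q(\delta,n+k)\le C\capa_n$. This proves the first statement.

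Let $L$ be the minimal $w$-length of a horizontal crossing. If $L>0$, let $u$ be the $w$-distance from the left side, divided by $L$ and truncated at $1$. Then $\capa_n\le\E(u)\le\|w\|_Q^Q/L^Q$. The vertical case follows by symmetry.
\end{proof}

\begin{proposition}
\label{pr:osc}
Let $K$ be a tile of level $k<n$, and let $z$ be a function on $\G_n(K^{(1)})$ that is monotone in $K^{(1)}$. Then
\[\osc(z,K)\le C\,\E(z,K^{(1)})^{1/Q}.\]
\end{proposition}

\begin{proof}
Write $E=\E(z,K^{(1)})$. For an edge $e$ of $\G_{n-k}$, let $w(e)$ be the sum of $|\nabla z|$ over the at most nine preimages of $e$ in $\G_n(K^{(1)})$ under $\pi_k$. Then $\|w\|_Q\le 9E^{1/Q}$. Let $P$ be the union of a horizontal and a vertical crossing given by Proposition~\ref{pr:crossing}. It is connected. Let $T$ be its preimage in $\G_n(K^{(1)})$.

In each tile of level $k$ the oscillation of $z$ on $T$ is at most $CE^{1/Q}$. If two such tiles share a side, then the parts of $T$ in them are joined by an edge, because $P$ meets all four sides. On this edge $|\nabla z|\le E^{1/Q}$. The tiles of level $k$ in $K^{(1)}$ span a connected subgraph of $\G_k$, by Lemma~\ref{lem:tiles}(1). Hence the oscillation of $z$ on $T$ is at most $CE^{1/Q}$.

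By Lemma~\ref{lem:tiles}(3), the fold of any path from $K$ to a boundary vertex of $K^{(1)}$ contains a crossing. So it meets $P$, and the path itself meets $T$. By monotonicity, $\min_Tz\le z(v)\le\max_Tz$ for every vertex $v\subset K$.
\end{proof}

\subsection{A Harnack inequality for differences}

The difference of two harmonic functions solves a linear equation. Since $Q<2$, its coefficients blow up where both gradients are small. The next proposition shows that this does no harm, provided the gradients are not small along a whole path.

\begin{proposition}
\label{pr:harnack}
For every $A>0$ there is $C_A$ with the following property. Let $K$ be a tile of level $k<n$ with $K^{(2)}\ne S$. Let $f$ and $g$ be functions on $\G_n(K^{(2)})$, harmonic in $K^{(2)}$, such that $z=f-g>0$. Put $W=|\nabla f|+|\nabla g|$. Suppose that for some $r>0$:
\begin{enumerate}
\item $\sum_eW(e)^Q\le Ar^Q$;
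\item every path in $\G_n(K^{(2)})$ from a vertex contained in $K^{(1)}$ to a boundary vertex of $K^{(2)}$ has $W$-length at least $r/A$.
\end{enumerate}
Then $\max_Kz\le C_A\min_Kz$.
\end{proposition}

\begin{proof}
For real numbers $a\ne b$ we have
\[(Q-1)(|a|+|b|)^{Q-2}\le\frac{\Phi(a)-\Phi(b)}{a-b}\le 4(|a|+|b|)^{Q-2}.\]
The first inequality follows from the formula for $\Phi'$. For the second we may assume that $a=1$ and $-1\le b<1$, and then the quotient is at most $2$. So we can write $\Phi(\nabla f)-\Phi(\nabla g)=\kappa\nabla z$, where
\[(Q-1)W^{Q-2}\le\kappa\le 4W^{Q-2}\]
on the edges with $W>0$. On the edges with $W=0$ we have $\nabla z=0$. We put $\kappa=0$ there and omit these edges from the sums below.

Let $\chi$ be $A/r$ times the $W$-distance from the set of boundary vertices of $K^{(2)}$, truncated at $1$. Then $\chi=0$ on the boundary vertices, $\chi=1$ on $K^{(1)}$, and $|\nabla\chi|\le AW/r$. By~\eqref{eq:weak},
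\[\sum_e\kappa\,\nabla z\,\nabla(\chi^2/z)=0.\]
On an edge $(v,v')$ we have the identity
\[\nabla z\,\nabla(\chi^2/z)=(\nabla\chi)^2-z(v)z(v')\bigl(\nabla(\chi/z)\bigr)^2.\]
If $\chi(v)=\chi(v')=1$, then the subtracted term is $(\nabla z)^2/(z(v)z(v'))$, which is at least $(\nabla\log z)^2$. Therefore
\[(Q-1)\sum_{e\in\G_n(K^{(1)})}W^{Q-2}(\nabla\log z)^2\le\sum_e\kappa(\nabla\chi)^2\le\frac{4A^2}{r^2}\sum_eW^Q\le 4A^3r^{Q-2}.\]
Since $Q<2$, H\"older's inequality gives
\[\E(\log z,K^{(1)})\le\left(\frac{4A^3r^{Q-2}}{Q-1}\right)^{Q/2}\left(Ar^Q\right)^{1-Q/2},\]
and the right-hand side does not depend on $r$. By Lemma~\ref{lem:monotone}, the function $z$, and hence $\log z$, is monotone in $K^{(1)}$. It remains to apply Proposition~\ref{pr:osc} to $\log z$.
\end{proof}

\section{Metrics with bounded sums}
\label{s:bounded}

From now on we assume that Theorem~\ref{th:sums} is false. We fix a metric $d_0$ of diameter $1$ in the gauge such that $\sup_n\Sigma_n(d_0)<\infty$.

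\subsection{A regular metric}

For a metric $d$ in the gauge, a \emph{$d$-ramp} is a $d$-Lipschitz function $\phi\colon S\to[0,1]$ equal to $0$ on $\{x\le 1/3\}$ and to $1$ on $\{x\ge 2/3\}$. Evaluating a ramp at one point of each tile, we get a function on $\G_n$ with the same boundary values as $u_n$, such that $|\nabla\phi(e)|\le C|v|_d$ for either end $v$ of $e$. Taking $d=d_0$, we conclude that
\begin{equation}
\label{eq:upper}
\sup_n\capa_n<\infty.
\end{equation}

\begin{lemma}
\label{lem:cutoff}
For every tile $K$ of level $k<n$ there is a function $\chi_K\colon\G_n\to[0,1]$ with $\E(\chi_K)\le C$ that equals $1$ on $K$ and vanishes outside the set of interior vertices of $K^{(1)}$.
\end{lemma}

\begin{proof}
Let $\chi_1$ be equal to $1$ on the column of level $k$ containing $K$. On each of the two adjacent columns let it be $u_{n-k}\circ\pi_k$ or $1-u_{n-k}\circ\pi_k$, whichever equals $1$ next to the column of $K$. Let it be $0$ elsewhere. Define $\chi_2$ in the same way using rows. Then $\chi_K=\min(\chi_1,\chi_2)$ has the required values, and its energy is at most $18\,\capa_{n-k}$.
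\end{proof}

\begin{lemma}
\label{lem:lower}
There is $c_1>0$ such that:
\begin{enumerate}
\item $\sum_{v\in\G_n(K)}|v|_{d_0}^Q\ge c_1|K|_{d_0}^Q$ for every tile $K$ of level at most $n$;
\item $\sum_{K\in\mathcal{P}}|K|_{d_0}^Q\ge c_1$ for every finite subdivision $\mathcal{P}$ of $S$ into tiles, possibly of different levels.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $n$ is greater than the level of $K$. Apply Proposition~\ref{pr:crossing} in $\G_n(K)$ to the weight $w(v,v')=|v|_{d_0}+|v'|_{d_0}$. The tiles of any crossing form a continuum of $d_0$-diameter at least $c|K|_{d_0}$, so its $w$-length is at least $c|K|_{d_0}$.

(2) We may assume that all tiles of $\mathcal{P}$ have level at least $2$. Let $n$ be greater than all their levels, and let $\phi$ be a fixed $d_0$-ramp. For $K\in\mathcal{P}$ define
\[\phi_K=\min_{K^{(1)}}\phi+\osc(\phi,K^{(1)})\,\chi_K,\]
and let $u(v)$ be the maximum of $\phi_K(v)$ over all $K\in\mathcal{P}$ with $v\subset K^{(1)}$. Then $\max_v\phi\le u(v)\le 1$ for every vertex $v$, and $u$ has the same boundary values as $u_n$.

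Suppose that $v$ and $v'$ are adjacent and $u(v)=\phi_K(v)>u(v')$, where $v\subset K^{(1)}$. If $v$ were a boundary vertex of $K^{(1)}$, we would have $u(v)=\min_{K^{(1)}}\phi\le\max_{v'}\phi\le u(v')$, since $v'$ meets $K^{(1)}$. So $v'\subset K^{(1)}$, and $u(v)-u(v')\le\phi_K(v)-\phi_K(v')$. It follows that
\[\capa_n\le\E(u)\le\sum_{K\in\mathcal{P}}\E(\phi_K)\le C\sum_{K\in\mathcal{P}}|K|_{d_0}^Q,\]
and we use Proposition~\ref{pr:crossing}.
\end{proof}

\begin{proposition}
\label{pr:regular}
There are a metric $d_1$ in the gauge and a finite measure $m$ on $\xo$ such that $m(K)\asymp|K|_{d_1}^Q$ for all tiles $K$.
\end{proposition}

\begin{proof}
Choose a sequence of levels $n$ along which $m_0(K)=\lim\sum_{v\in\G_n(K)}|v|_{d_0}^Q$ exists for every tile $K$. Then $m_0$ is a finite measure on $\xo$, and $m_0(K)\ge c_1|K|_{d_0}^Q$.

Put $A=2m_0(S)/c_1$, and call a tile $K$ \emph{heavy} if $m_0(K)>A|K|_{d_0}^Q$. Let $F_n\subset\xo$ be the set of sequences whose tiles of levels at most $n$ are not heavy. Apply Lemma~\ref{lem:lower}(2) to the subdivision consisting of the maximal heavy tiles of level at most $n$ and of the tiles of level $n$ that make up $F_n$. We get
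\[c_1\le m_0(S)/A+m_0(F_n)/c_1.\]
Hence $F=\bigcap_nF_n$ has measure at least $c_1^2/2$. By~\eqref{eq:lebesgue}, there is a sequence $(K_k)\in F$ with $m_0(K_k\setminus F)=o(m_0(K_k))$.

Fix a tile $K$. The ratio $|\psi_{K_k}(K)|_{d_0}/|K_k|_{d_0}$ is bounded below independently of $k$, and $K_k$ is not heavy. So $m_0(\psi_{K_k}(K))/m_0(K_k)$ is also bounded below. Therefore, for large $k$ the cylinder $\psi_{K_k}(K)$ meets $F$, and this tile is not heavy. Thus
\[c_1|\psi_{K_k}(K)|_{d_0}^Q\le m_0(\psi_{K_k}(K))\le A|\psi_{K_k}(K)|_{d_0}^Q.\]
Now let $d_1$ be a limit of the zooms $(d_0)_{K_k}$, and let $m(K)$ be the limit of the ratios $m_0(\psi_{K_k}(K))/|K_k|_{d_0}^Q$, along a subsequence for which all these limits exist.
\end{proof}

If $d_0$ is Ahlfors $Q$-regular to begin with, then one can take $d_1=d_0$.

\subsection{A harmonic function adapted to the metric}

We say that functions $h_j$ on $\G_{n_j}$, where $n_j\to\infty$, \emph{converge uniformly} to $h\colon S\to\R$ if the supremum of $|h_j(v)-h(\xi)|$ over all $\xi\in v\in\G_{n_j}$ tends to $0$.

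\begin{proposition}
\label{pr:blowup}
There are a metric $d$ in the gauge, a continuous function $h\colon S\to\R$, and functions $h_j$ on $\G_{n_j}$ converging uniformly to $h$, such that:
\begin{enumerate}
\item $h_j$ is harmonic at every vertex contained in $(0,1)^2$;
\item $\osc(h,K)\le C|K|_d$ for every tile $K$;
\item for every tile $K$ and all sufficiently large $j$,
\[\E(h_j,K)\ge c|K|_d^Q,\qquad\E(h_j,K^{(2)})\le C|K|_d^Q.\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $d_1$ and $m$ be as in Proposition~\ref{pr:regular}. For a vertex $v$ of $\G_n$ put $\nu_n(v)=\sum_{e\ni v}|\nabla u_n(e)|^Q$, and extend $\nu_n$ additively to tiles of lower levels. The total mass $2\capa_n$ is bounded, by~\eqref{eq:upper}. So along a sequence of levels $\nu_n(K)\to\nu(K)$ for all tiles $K$, where $\nu$ is a finite measure on $\xo$.

Let us show that $\nu$ is not singular with respect to $m$. Let $\phi$ be a $d_1$-ramp. Applying~\eqref{eq:weak} to $u_n$ and $\varphi=\phi-u_n$, we get
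\[c\le\capa_n=\sum_e\Phi(\nabla u_n)\nabla\phi\le C\sum_{v\in\G_n}\nu_n(v)^{1-1/Q}m(v)^{1/Q}.\]
Let $U\subset\xo$ be a finite union of cylinders. Using H\"older's inequality separately on $U$ and on its complement $U^c$, and passing to the limit, we obtain
\[c\le\nu(U)^{1-1/Q}m(U)^{1/Q}+\nu(U^c)^{1-1/Q}m(U^c)^{1/Q}.\]
If $\nu$ were singular, we could make both $m(U)$ and $\nu(U^c)$ arbitrarily small, which is impossible.

Hence there is a sequence $(K_k)$ satisfying~\eqref{eq:lebesgue} with $0<a<\infty$. For a fixed tile $K$, the ratio $m(\psi_{K_k}(K))/m(K_k)$ is bounded below. So for all large $k$
\[\nu(\psi_{K_k}(K))\asymp a\,|\psi_{K_k}(K)|_{d_1}^Q,\]
with constants independent of $K$. Choose levels $n(k)\ge 3k$ from our sequence so large that $|\nu_{n(k)}-\nu|$ is at most $a\,m/k$ on $\psi_{K_k}(K)$ for all tiles $K$ of level at most $k$. Define a function on $\G_{n(k)-k}$ by
\[g_k=\frac{u_{n(k)}\circ\psi_{K_k}}{a^{1/Q}|K_k|_{d_1}}.\]
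It satisfies (1). Pass to a subsequence along which the zooms $(d_1)_{K_k}$ converge to a metric $d$.

The upper bound in (3) for $g_k$ follows by adding the masses of the at most $25$ tiles that make up $K^{(2)}$. For the lower bound, note that $K$ contains a tile $K'$, two levels deeper, that does not meet the boundary of the square of $K$. Every edge with an end in $K'$ belongs to the graph of $K$. So $\E(g_k,K)\ge c|K'|_d^Q\ge c|K|_d^Q$ for large $k$.

Choose a tile $K_*$ with $K_*^{(1)}\subset(0,1)^2$. By Lemma~\ref{lem:monotone} and Proposition~\ref{pr:osc}, for every tile $K\subset K_*$ we have $\osc(g_k,K)\le C|K|_d$ for large $k$. By (3), the same bound holds for $|\nabla g_k|$ on the edges leaving $K$. So the functions $g_k$ are asymptotically equicontinuous on the connected set $K_*$. After adding constants and passing to a subsequence, they converge uniformly on $K_*$ to a continuous function satisfying (2). It remains to pull back the functions and the metric by $\psi_{K_*}$.
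\end{proof}

We fix $d$, $h$, and $h_j$ for the rest of the paper. The conclusions of the proposition remain true if we change the sign of $h$ and $h_j$, or add a constant to them.

\subsection{Level sets}

\begin{proposition}
\label{pr:level}
Let $K$ be a tile of level $k$ with $K^{(2)}\subset(0,1)^2$. Then for every continuum $\gamma\subset K^{(1)}$ with $|\gamma|\ge N^{-k}$ we have
\[\osc(h,\gamma)\ge c|K|_d.\]
\end{proposition}

\begin{proof}
Write $r=|K|_d$, and suppose that $\osc(h,\gamma)\le\epsilon r$ for some $\epsilon\in(0,1)$. We have to bound $\epsilon$ from below. Let $a$ be one of the values of $h$ on $\gamma$.

Among the tiles $F\subset K^{(1)}$ of level at least $k$ that meet $\gamma$ and satisfy $|F|_d\le\epsilon r$, take the maximal ones. They form a finite cover $\mathcal{F}$ of $\gamma$, and no two of them have a vertex in common. By maximality, $|F|_d\ge c\epsilon r$ for $F\in\mathcal{F}$. Since $\gamma$ is connected, $\sum_{F\in\mathcal{F}}|F|_d\ge|\gamma|_d\ge cr$. So $\mathcal{F}$ has at least $c/\epsilon$ elements, and for large $j$
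\begin{equation}
\label{eq:slab}
\sum_{F\in\mathcal{F}}\E(h_j,F)\ge c\,\epsilon^{Q-1}r^Q.
\end{equation}

By Proposition~\ref{pr:blowup}(2), there is $t\le C\epsilon r$ such that, for large $j$, we have $|h_j-a|\le t$ on all tiles of $\mathcal{F}$. Let $f=\max(-t,\min(t,h_j-a))$. Let $\chi$ be the maximum of the functions $\chi_{K'}$ of Lemma~\ref{lem:cutoff} over the tiles $K'\subset K^{(1)}$ of level $k$. It equals $1$ on $K^{(1)}$, vanishes outside the set of interior vertices of $K^{(2)}$, and has energy at most $C$.

We have $\nabla(\chi f)=\bar\chi\nabla f+\bar f\nabla\chi$, where the bar denotes the average over the two ends of an edge. By~\eqref{eq:weak} and H\"older's inequality,
\[\sum_e\bar\chi\,\Phi(\nabla h_j)\nabla f=-\sum_e\bar f\,\Phi(\nabla h_j)\nabla\chi\le t\,\E(h_j,K^{(2)})^{1-1/Q}\E(\chi)^{1/Q}\le C\epsilon r^Q.\]
All terms on the left are non-negative, and on the edges inside a tile of $\mathcal{F}$ they equal $|\nabla h_j|^Q$. Comparing with~\eqref{eq:slab}, we get $\epsilon^{2-Q}\ge c$. Since $Q<2$, this is the required bound.
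\end{proof}

\begin{example}
The full square has $Q=2$, and its conformal dimension is attained. The coordinate function $h(x,y)=x$ satisfies the conclusions of Proposition~\ref{pr:blowup}, but it is constant on vertical segments. So it is here that the holes of the carpet enter the proof.
\end{example}

\begin{corollary}
\label{cor:paths}
Let $K$ be a tile with $K^{(3)}\subset(0,1)^2$. For all sufficiently large $j$, every path in $\G_{n_j}(K^{(2)})$ from a vertex contained in $K^{(1)}$ to a boundary vertex of $K^{(2)}$ has $|\nabla h_j|$-length at least $c|K|_d$.
\end{corollary}

\begin{proof}
The path starts in a tile $K'\subset K^{(1)}$ of the same level as $K$. Follow it until it first reaches a boundary vertex of $K'^{(1)}$. By Lemma~\ref{lem:tiles}(3) and Proposition~\ref{pr:level}, the oscillation of $h$ on the union of the tiles passed is at least $c|K|_d$. Now use the uniform convergence of $h_j$ to $h$.
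\end{proof}

\begin{corollary}
\label{cor:noextrema}
The function $h$ has no local extrema in $S\cap(0,1)^2$.
\end{corollary}

\begin{proof}
Suppose that $h\le h(\xi)$ near $\xi$, and let $K$ be a small tile containing $\xi$. For $\delta>0$ and large $j$, Proposition~\ref{pr:harnack} applies to the constant function $f=h(\xi)+\delta$ and $g=h_j$, with $r=|K|_d$. Its hypotheses hold by Proposition~\ref{pr:blowup}(3) and Corollary~\ref{cor:paths}, with $A$ independent of $j$ and $\delta$. Letting $j\to\infty$ and then $\delta\to 0$, we see that $h$ is constant on $K$. This contradicts Proposition~\ref{pr:level}. Minima are treated in the same way.
\end{proof}

\section{Mirrors}
\label{s:mirrors}

\subsection{One-sided extrema}

\begin{defi}
Let $\ell$ be a grid line of level $k_0$, and let $\xi\in S\cap\ell$. We say that $\ell$ is a \emph{mirror at $\xi$} if the reflection $\sigma$ in $\ell$ permutes the tiles of level $k_0$ containing $\xi$.
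\end{defi}

The union $U$ of these tiles is a neighborhood of $\xi$ in $S$, and $\sigma$ is an automorphism of $\G_n(U)$ for all $n\ge k_0$. So $\sigma$ preserves harmonicity near $\xi$. Near $\xi$, the set $S\cap\ell$ consists of one or two segments issuing from $\xi$. By condition (2) of Definition~\ref{def:carpet}, every small square with a side on one of these segments contains a tile of its level.

\begin{proposition}
\label{pr:mirror}
Let $\ell$ be a mirror at $\xi\in S\cap(0,1)^2$, and let $H$ be a closed half-plane bounded by $\ell$. Then the restriction of $h$ to $S\cap H$ has no local extremum at $\xi$.
\end{proposition}

\begin{proof}
We may assume that $\ell$ is vertical, that $h(\xi)=0$, and that $h\le 0$ near $\xi$ on and to the left of $\ell$. We will show that $h\le 0$ near $\xi$ to the right of $\ell$ as well, contradicting Corollary~\ref{cor:noextrema}.

Near $\xi$ define $g=-h\circ\sigma$, $g_j=-h_j\circ\sigma$, and
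\[z_\theta=\theta g-(1-\theta)h,\qquad 0\le\theta\le 1.\]
Let $V_k$ be the set of points of $S$ on or to the right of $\ell$ whose coordinates differ from those of $\xi$ by at most $4N^{-k}$. Put $r_k=|V_k\cup\sigma(V_k)|_d$. We consider only large $k$, so that everything below happens in a small neighborhood of $\xi$. Then $z_1=g\ge 0$ on $V_k$. On $\ell\cap V_k$ we have $z_\theta=-h\ge 0$ for all $\theta$.

We claim that there are $\epsilon>0$ and an integer $i\ge 1$, independent of $k$ and $\theta$, with the following property:
\begin{equation}
\label{eq:claim}
\text{if $z_\theta\ge 0$ on $V_k$, then $z_{\theta'}\ge 0$ on $V_{k+i+2}$ for $\theta'=\max(0,\theta-\epsilon)$.}
\end{equation}
Starting from $\theta=1$ and applying~\eqref{eq:claim} finitely many times, we get $z_0=-h\ge 0$ on some $V_k$, as required. We prove~\eqref{eq:claim} in three steps.

\emph{Step 1: a rectangle with good ends.} Suppose first that $S\cap\ell$ contains segments both above and below $\xi$. Let $I^+$ and $I^-$ be the sets of points of $\ell$ above and below $\xi$, respectively, whose distance from $\xi$ is between $N^{-k}$ and $2N^{-k}$. By Proposition~\ref{pr:level}, $\osc(h,I^\pm)\ge 2c_2r_k$ for a constant $c_2>0$. Since $h\le 0$ on $I^\pm$, there are points $\zeta^\pm\in I^\pm$ with $h(\zeta^\pm)\le-2c_2r_k$.

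By Proposition~\ref{pr:blowup}(2) and~\eqref{eq:qs}, we can choose $i\ge 1$, independent of $k$, so that the oscillation of $h$ on each tile of level $k+i$ in $V_k\cup\sigma(V_k)$ is at most $c_2r_k$. Let $T^\pm$ be a tile of level $k+i$ to the right of $\ell$ containing $\zeta^\pm$. Then $h\le-c_2r_k$ on $T^\pm$ and on $\sigma(T^\pm)$. Hence
\begin{equation}
\label{eq:ends}
z_\theta\ge c_2r_k\quad\text{on $T^+\cup T^-$.}
\end{equation}
Let $D$ be the column of tiles of level $k+i$ along $\ell$ from $T^-$ to $T^+$. It is the intersection of $S$ with a rectangle. Let $J\subset S$ be the right side of this rectangle.

If $S\cap\ell$ contains only one segment at $\xi$, say the upper one, then $\xi$ is a vertex of the grid, and no point of $S$ close to $\xi$ lies lower than $\xi$. In this case we choose only $T^+$, and let $D$ be the column from $\xi$ to $T^+$.

In both cases $V_{k+i+2}\subset D\subset V_k$, and every boundary vertex of $D$ meets $\ell$, $J$, or $T^\pm$. Moreover,
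\begin{equation}
\label{eq:size}
|h|+|g|\le Cr_k\quad\text{on $D$.}
\end{equation}
This follows from Proposition~\ref{pr:blowup}(2), because $D$ and $\sigma(D)$ are covered by chains of boundedly many tiles of level $k$ passing through $\xi$.

\emph{Step 2: a lower bound on $J$.} Let $K\subset D$ be a tile of level $k+i+2$ meeting $J$. The distance from $J$ to $\ell$ is $N^2\ge 9$ times the side of $K$, so $K^{(3)}\subset V_k$. We also have $|K|_d\asymp|\sigma(K)|_d$.

For $\delta>0$, apply Proposition~\ref{pr:harnack} to the functions $\theta g_j+\delta$ and $(1-\theta)h_j$, with $r=|K|_d$. Their difference is positive on $K^{(2)}$ for large $j$, since $z_\theta\ge 0$ on $V_k$. Here
\[W=\theta|\nabla g_j|+(1-\theta)|\nabla h_j|.\]
Hypothesis (1) follows from Proposition~\ref{pr:blowup}(3) for $K$ and $\sigma(K)$. Hypothesis (2) follows from Corollary~\ref{cor:paths}, applied to $K$ if $\theta\le 1/2$ and to $\sigma(K)$ if $\theta\ge 1/2$. The constant $A$ does not depend on $k$, $\theta$, $\delta$, or $j$. Letting $j\to\infty$ and then $\delta\to 0$, we get
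\[\max_Kz_\theta\le C\min_Kz_\theta.\]
The tiles $K$ form a chain of at most $5N^{i+2}$ tiles that covers $J$ and starts in $T^+$. So~\eqref{eq:ends} implies that $z_\theta\ge c_3r_k$ on $J\cup T^\pm$, where $c_3>0$ does not depend on $k$ or $\theta$.

\emph{Step 3: comparison.} We have $z_{\theta'}=z_\theta-(\theta-\theta')(g+h)$. By~\eqref{eq:size} and Step~2, if $\epsilon$ is a sufficiently small constant, then $z_{\theta'}\ge 0$ on $J\cup T^\pm$. We also have $z_{\theta'}\ge 0$ on $\ell\cap D$. By Lemma~\ref{lem:monotone}, the function $\theta'g_j-(1-\theta')h_j$ attains its minimum over $\G_{n_j}(D)$ at a boundary vertex of $D$. Letting $j\to\infty$, we conclude that $z_{\theta'}\ge 0$ on $D$. This proves~\eqref{eq:claim}.
\end{proof}

\subsection{Two tiles on the side of a hole}

\begin{proof}[Proof of Theorem~\ref{th:sums}]
It remains to show that no continuous function satisfies both Corollary~\ref{cor:noextrema} and Proposition~\ref{pr:mirror}.

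Choose a tile of level $1$ lying directly above a square that does not belong to $\alb$. Let $A_1$ and $A_2$ be two adjacent tiles of level $2$ in its bottom row, with $A_1$ on the left. Let $K_1$ be the tile of level $3$ in the lower right corner of $A_1$, and let $K_2$ be the one in the lower left corner of $A_2$. Denote by $\beta$ and $\omega$ the lower and the upper end of the common side of $K_1$ and $K_2$. For the standard carpet one can take $\beta=(4/9,2/3)$ and $\omega=(4/9,19/27)$.

Both tiles lie in $(0,1)^2$. By condition (2) of Definition~\ref{def:carpet}, each of them has neighbors of level $3$ on the left, on the right, and above. The squares of level $3$ that touch them from below lie in the hole.

We claim that the maximum and the minimum of $h$ on $K_i$ can be attained only at the two upper corners of $K_i$. Let $\xi$ be any other point of $K_i$. If $\xi$ is on the left, right, or upper side, then exactly two tiles of level $3$ contain $\xi$, namely $K_i$ and its neighbor across this side. This includes the two lower corners. So the line through this side is a mirror at $\xi$, and $K_i$ is a neighborhood of $\xi$ in the part of $S$ on one side of it. By Proposition~\ref{pr:mirror}, $\xi$ is not a point of extremum of $h$ on $K_i$. In the remaining case $K_i$ is a neighborhood of $\xi$ in $S$, and we use Corollary~\ref{cor:noextrema}.

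In particular, $h$ is not constant on $K_i$. So one upper corner of $K_i$ is the only point of maximum, and the other is the only point of minimum. The point $\omega$ is an upper corner of both tiles, and $\beta$ belongs to both of them. Therefore $h(\beta)\ne h(\omega)$. If $h(\beta)<h(\omega)$, then $\omega$ is the point of maximum on both $K_1$ and $K_2$. Otherwise it is the point of minimum on both.

In either case, the restriction of $h$ to the part of $S$ on and below the horizontal line through $\omega$ has a local extremum at $\omega$. All four squares of level $3$ around $\omega$ contain tiles, so this line is a mirror at $\omega$. This contradicts Proposition~\ref{pr:mirror}, and finishes the proof of Theorems~\ref{th:sums} and~\ref{th:main}.
\end{proof}

\end{document}
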